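\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\s}{\underline{s}}
\newcommand{\rr}{\underline{r}}
\newcommand{\Et}{\tilde{E}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}

\title[Escaping endpoints of every exponential map]{Infinity is an explosion point for the escaping endpoints of every exponential map}
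\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37F10; Secondary 37F20, 37F50, 54F15}

\begin{document}

\begin{abstract}
Let $\Et(f_a)$ be the set of escaping endpoints of $f_a(z)=e^z+a$. Alhabib and Rempe-Gillen showed that $\Et(f_a)\cup\{\infty\}$ is connected for all $a\in\C$, and conjectured that $\Et(f_a)$ is always totally separated. We prove their conjecture, which settles a question of Schleicher. It follows that every dynamic ray of every exponential map is nowhere dense in the Julia set. This answers Rempe's question whether a ray can accumulate on the whole plane.

The proof has two main steps. We join each irrationally indifferent cycle to the singular value by a continuum of non-escaping points, with no condition on the rotation number. We also show that a periodic ray lands at each repelling periodic point whenever the singular value does not escape.
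\end{abstract}

\maketitle

\section{Introduction}

Two points of a topological space are \emph{separated} if some open and closed subset contains just one of them. The space is \emph{totally separated} if this holds for every pair of distinct points. If $A\subset\C$ is totally separated while $A\cup\{\infty\}$ is connected, then $\infty$ is called an \emph{explosion point} for $A$.

Such sets arise in the iteration of the exponential maps
\[ f_a\colon\C\to\C,\qquad z\mapsto e^z+a . \]
For $a<-1$, the Julia set $J(f_a)$ is a union of disjoint curves to infinity, and Mayer \cite{M} discovered that $\infty$ is an explosion point for the set of their finite ends. For other parameters the Julia set may be the whole plane. However, Schleicher and Zimmer \cite{SZ} showed that the \emph{escaping set} $I(f_a)=\{z\colon f_a^n(z)\to\infty\}$ is always organised into curves, called \emph{dynamic rays}, together with some of their ends. We use the terminology of \cite{AR}.

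\begin{defn}[Hairs and endpoints]
A point is \emph{on a hair} if it is an interior point of an arc in $I(f_a)$. An \emph{endpoint} is a point that is not on a hair, but is one end of an arc whose other points all escape. We write $\Et(f_a)$ for the set of endpoints that belong to $I(f_a)$.
\end{defn}

Schleicher asked whether $\infty$ is an explosion point for $\Et(f_a)$ for all $a$. Alhabib and Rempe-Gillen \cite{AR} proved that $\Et(f_a)\cup\{\infty\}$ is always connected. They obtained total separation under additional hypotheses, for instance when the singular value $a$ is in the Fatou set or can be reached along a ray, and conjectured that no hypothesis is needed \cite[Conjecture~1.6]{AR}. (For later work on the topology of endpoint sets, see \cite{ER,L}.) Our main result confirms this.

\begin{thm}[Explosion for all parameters]\label{thm:main}
For every $a\in\C$, the set $\Et(f_a)$ is totally separated. Hence $\infty$ is an explosion point for $\Et(f_a)$.
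\end{thm}

The difficulty is that, for a general parameter, there has been no control over where a ray goes as its potential decreases. Rempe asked whether a ray can accumulate on the entire plane \cite[Question~12.2]{R2}, and it was shown in \cite{AR} that a dense ray would make $\Et(f_a)$ connected. We can now exclude this.

\begin{cor}[Rays are nowhere dense]\label{cor:dense}
Let $a\in\C$. The closure of a path-connected component of $I(f_a)$ contains at most one escaping endpoint, and is nowhere dense in $J(f_a)$. In particular, no dynamic ray accumulates on the whole Julia set.
\end{cor}

Two kinds of maps were left open in \cite[\S8]{AR}: those with an irrationally indifferent cycle, and those (conjectured not to exist) with non-escaping singular value and a repelling cycle at which no periodic ray lands. We deal with both.

\subsection*{Siegel and Cremer cycles}
In the first case one cannot expect the singular value to be reached along a ray. It was suggested in \cite{AR} that non-escaping points should be used instead, and we show that this is possible.

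\begin{thm}[Joining the cycle to the singular value]\label{thm:continuum}
Suppose that $f_a$ has an irrationally indifferent cycle. Then there is a compact connected set $X\subset\C\setminus I(f_a)$ that contains $a$ and a point of the cycle.
\end{thm}

The closest earlier result is due to Fu, Yang and Zhang \cite{FYZ}. For an invariant Siegel disc whose rotation number has bounded type, they proved that an internal ray lands at the singular value. Theorem~\ref{thm:continuum} gives a continuum rather than an arc, but allows every period and every irrational rotation number, including Cremer cycles. For quadratic polynomials, the \emph{Mother Hedgehog} of Dudko and Lyubich \cite{DL} plays a similar role. Our proof does not use their theory.

\subsection*{Repelling cycles}
The second case does not occur.

\begin{thm}[Landing at repelling points]\label{thm:landing}
If $a\notin I(f_a)$, then each repelling periodic point of $f_a$ is the landing point of a periodic dynamic ray.
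\end{thm}

This was conjectured by Rempe \cite{R1}, who proved it with the possible exception of one cycle; see also \cite{BF2}. Benini and Lyubich \cite{BL} proved it when the orbit of $a$ is bounded, and Benini and Rempe \cite{BR} extended their result to entire functions with bounded postsingular set.

\subsection*{Idea of the proofs}
For Theorem~\ref{thm:continuum}, we remove from the plane a forward-invariant collection of hairs and its first $n$ preimages. Around an indifferent fixed point $\alpha$ this leaves a simply connected domain $\Omega_n$, and $f_a$ maps $\Omega_{n+1}$ onto $\Omega_n\setminus\{a\}$ as a universal covering. Let $y$ measure the distance of $a$ from the boundary when $\Omega_n$ is uniformised by a disc centred at $\alpha$. The Schwarz lemma shows that, in this coordinate, the map differs from a rotation by a term of mean size $O(y^2)$. So it behaves like a rotation for about $1/y$ steps (Section~\ref{sec:rotation}). On the other hand, the logarithmic singularity over $a$ keeps the return maps away from the identity. In Section~\ref{sec:continuum} we combine these two facts to show that the geodesics from $\alpha$ to $a$ in the deeper domains stay in a compact subset of $\Omega_n$. Their limit is the set $X$, which we use in Section~\ref{sec:neutral} to separate endpoints. The estimates of Section~\ref{sec:rotation} are in the spirit of those of Yoccoz for analytic circle maps \cite{Y}.

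For Theorem~\ref{thm:landing}, we follow Douady and \cite{BL} in pulling back fundamental segments of rays, but the singular orbit may now be dense. We stop it just after its real part has reached a record value $R$. The next point has modulus about $e^R$, while the pullbacks that concern us stay much closer to the origin for $e^{R/4}$ steps. So the singular orbit does not obstruct them during that time, and a counting argument produces a periodic ray long before it ends (Section~\ref{sec:landing}). Theorem~\ref{thm:main} is deduced in Section~\ref{sec:conclusion}.

\subsection*{Basic notation}
We write $f=f_a$, $\D$ for the unit disc, $\HH$ for the upper half-plane and $B(z,r)$ for a Euclidean disc. The \emph{height} of a point is its imaginary part. The hyperbolic density and the Green's function of a domain $D$ are $\rho_D$ and $\Gr_D$. An \emph{address} is a sequence $\s=s_0s_1\dots$ of integers, $\sigma$ is the shift map, and $F(t)=e^t-1$. The letters $C$ and $c$ denote positive constants that may change from line to line.

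\section{Known results on rays and endpoints}\label{sec:known}

We use the following results of Alhabib and Rempe-Gillen.

\begin{thm}[{\cite{AR}}]\label{thm:AR}
Let $a\in\C$.
\begin{enumerate}[(a)]
\item The set $\Et(f)\cup\{\infty\}$ is connected.
\item If $a\in I(f)$, then $\Et(f)$ is totally separated.
\item If $f$ has no irrationally indifferent cycle, and each repelling periodic point is the landing point of a periodic ray, then $\Et(f)$ is totally separated.
\item Two escaping endpoints in the closure of the same path-connected component of $I(f)$ are not separated in $\Et(f)$.
\item If $A\subset\C$ and $A\cup\{\infty\}$ is connected, then so is $f^{-1}(A)\cup\{\infty\}$.
\end{enumerate}
\end{thm}

In that paper these are, in order, Theorem~1.4; Theorem~1.3 with Corollary~4.5; Theorem~8.1; Theorem~5.1; and Lemma~4.3. The proof of (c) is given there in outline, as a deduction from the combinatorial theory of exponential parameter space due to Rempe and Schleicher. We use (c) only in Section~\ref{sec:conclusion}.

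For the next statement, see \cite{SZ,R2} and \cite[\S\S3--4]{AR}.

\begin{prop}[Dynamic rays]\label{prop:rays}
Suppose that $a\notin I(f)$.
\begin{enumerate}[(a)]
\item For each bounded address $\s$ there is an injective curve $g_{\s}\colon(0,\infty)\to I(f)$, and $f(g_{\s}(t))=g_{\sigma(\s)}(F(t))$. These rays are pairwise disjoint, and $g_{m\s}=g_{0\s}+2\pi i m$. If $R$ is large enough and $2\pi|s_j|\leq e^{R/2}$ for all $j$, then
\begin{equation}\label{eqn:tail}
|g_{\s}(t)-t-2\pi i s_0|\leq 1\qquad (t\geq R).
\end{equation}
\item For every $R$ there is a closed set $K\subset\{\re z>R\}$ with $f(K)\subset K$ that is entered by every escaping orbit. Its components are arcs to infinity, all of whose points, except possibly the finite end, lie on hairs. These arcs have distinct addresses, on which $f$ acts by $\sigma$, and their vertical order is the lexicographic order. An arc that contains an escaping endpoint has an unbounded address.
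\end{enumerate}
\end{prop}

The estimate \eqref{eqn:tail} reflects the fact that a branch of $f^{-1}$ maps $B(F(t)+2\pi is_1,1)$ into $B(t+2\pi is_0,1)$. Finally, we need the landing theorem of Rempe \cite[Theorem~1]{R1} and the separation theorem of Benini and Fagella \cite[Proposition~A and Theorem~C]{BF1}.

\begin{thm}[Periodic rays]\label{thm:periodic}
Suppose that $a\notin I(f)$, and let $\nu\geq1$. Each ray that is fixed by $f^\nu$ lands at a repelling or parabolic periodic point. Only finitely many of these rays share their landing point with another one. The union $\Gamma$ of these finitely many rays and their landing points separates any two fixed points of $f^\nu$ at which no ray fixed by $f^\nu$ lands.
\end{thm}

\section{Near-rotations}\label{sec:rotation}

Fix an irrational number $\theta$ with continued fraction convergents $p_k/q_k$. Recall that, for $k\geq2$,
\[ q_{k+2}\geq 2q_k\qquad\text{and}\qquad \frac1{2q_k}<|q_{k-1}\theta-p_{k-1}|<\frac1{q_k}. \]
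Moreover, modulo one, the points $j\theta$ with $0\leq j<q_k$ are $1/(2q_k)$-separated and $2/q_k$-dense. In this section all constants are absolute.

\begin{defn}[Near-rotations]
A \emph{near-rotation of size $y>0$} is a holomorphic map $G(z)=z-\theta+u(z)$ on $\{\im z>y\}$ with the following properties. The function $u$ is $1$-periodic and tends to $0$ as $\im z\to\infty$. Furthermore $\im u=V_2-V_1$, where $V_1$ and $V_2$ are non-negative $1$-periodic harmonic functions whose means over horizontal lines are at most $2y^2$.
\end{defn}

With $V=V_1+V_2$, the gradient estimate for positive harmonic functions gives
\begin{equation}\label{eqn:V}
|\im u(z)|\leq V(z)\quad\text{and}\quad |u'(z)|\leq 2V(z)/\im z\qquad(\im z\geq 2y).
\end{equation}

\begin{lem}[Orbits of near-rotations]\label{lem:rotation}
There is a constant $M_0\geq 100$ with the following property. Let $G$ be a near-rotation of size $y$, let $k\geq 2$, and suppose that $q=q_k\leq 1/(M_0y)$. If $\im z\geq M_0y$, then $z_j=G^j(z)$ is defined for $0\leq j\leq q$, and
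\begin{enumerate}[(a)]
\item $|\im z_j-\im z|\leq y$ and $|(G^j)'(z)-1|\leq 1/10$;
\item modulo one, the real parts of $z_0,\dots,z_{q-1}$ are $1/(4q)$-separated and $4/q$-dense;
\item $|z_q-z+q\theta|\leq y$.
\end{enumerate}
\end{lem}

\begin{proof}
Set $\eps(t)=y^2(q+1/t)$. We shall choose a constant $C_1$, and then $M_0$ much larger than $C_1$. For $t\geq M_0y/2$, the quantities $\eps(t)/t$, $q\eps(t)$ and $\eps(t)/y$ are at most $C/M_0$, and hence as small as we wish. Call $\eta\geq M_0y/2$ \emph{good} if, whenever $t=\im z\geq\eta$ and $0\leq j\leq q$, the point $z_j$ is defined and
\begin{equation}\label{eqn:good}
|\im z_j-t|\leq C_1\eps(t),\qquad |(G^j)'(z)-1|\leq C_1\eps(t)/t .
\end{equation}
By Harnack's inequality, $V\leq Cy^2$ above height $1/2$. So $\eta=1$ is good by \eqref{eqn:V}, provided that $C_1$ is large enough.

\smallskip\noindent
\emph{Step 1. If $\eta$ is good, then (b) holds at all heights $t\geq2\eta$.}
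On $\{\im z\geq\eta\}$, consider
\[ \Phi(z)=\frac1q\sum_{j=0}^{q-1}(G^j(z)+j\theta)\qquad\text{and}\qquad \Delta(z)=G^q(z)-z+q\theta. \]
Then $\Phi(z+1)=\Phi(z)+1$, $|\Phi'-1|\leq1/10$ and $\Phi\circ G=\Phi-\theta+\Delta/q$. Fix $t\geq 2\eta$, and let $m$ be the maximum of $|\Delta|$ on the line at height $t$. Above height $0.9t$ we have $|(G^j)'-1|\leq\kappa:=2C_1\eps(t)/t$, and in particular $|\Delta'|\leq\kappa$. So, for $z$ on the line,
\begin{equation}\label{eqn:Phi}
|\Phi(z_j)-\Phi(z)+j\theta|\leq m+\eps(t)\qquad(0\leq j<q).
\end{equation}
Hence every point of the line is within $C(m+1/q)$ of some $z_j$, modulo one.

The function $\E(z)=G^q(z)+p_k-z$ differs from $\Delta$ by a constant of modulus at most $1/q$. Since iterates of $G$ commute,
\begin{equation}\label{eqn:commute}
\E(z_j)=G^j(z+\E(z))-G^j(z).
\end{equation}
Thus $|\Delta(z_j)-\Delta(z)|\leq\kappa|\E(z)|\leq\kappa(m+1/q)$. It follows that the oscillation of $\Delta$ on the line is at most $C\kappa(m+1/q)$. But $\Delta$ is periodic, holomorphic and vanishes at $i\infty$, so its mean on the line is zero. As $\kappa$ is small, we conclude that
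\begin{equation}\label{eqn:m}
m\leq C\kappa/q .
\end{equation}
The right-hand side of \eqref{eqn:Phi} is therefore less than $1/(100q)$, and so is $|\im z_j-t|$. Now (b) follows from the corresponding property of the points $j\theta$.

\smallskip\noindent
\emph{Step 2. If $\eta\leq1$ is good, then so is $\eta'=\max(\eta/2,M_0y/2)$.}
Consider a vertical segment from height $\eta'$ to a point $w$ of height $2\eta$. We prove \eqref{eqn:good} on this segment by induction on $j$. Suppose that it holds up to some $j<q$, and let $z$ be a point of the segment with height $t\leq\eta$. For $l\leq j$ we then have $|z_l-w_l|\leq2\eta$ and $\eta/4\leq\im z_l\leq 2\eta$. By Harnack's inequality,
\[ V(z_l)\leq\frac C\eta\int_{|x-\re w_l|\leq\eta/2}V(x+i\eta)\,dx . \]
By Step 1, applied to $w$, these intervals cover each point of $\R/\Z$ at most $C(1+q\eta)$ times. So $\sum_{l\leq j}V(z_l)\leq C\eps(t)$, where $C$ does not depend on $C_1$. By \eqref{eqn:V}, this gives \eqref{eqn:good} for $j+1$, if $C_1$ was chosen large enough.

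\smallskip
Hence $M_0y/2$ is good, which proves (a) and (b). At height $1/q$, \eqref{eqn:m} reads $|\Delta|\leq CC_1y^2q$, and the same bound holds higher up by the maximum principle. Below this height, $|\Delta'(z)|\leq 2C_1y^2/(\im z)^2$. Integrating downwards, we obtain $|\Delta(z)|\leq CC_1\eps(\im z)\leq y$, which is (c).
\end{proof}

\section{Nested domains around an indifferent fixed point}\label{sec:continuum}

The following result is the core of Theorem~\ref{thm:continuum}.

\begin{thm}[A continuum in a nest of coverings]\label{thm:nest}
Let $\Omega_0\supset\Omega_1\supset\cdots$ be simply connected proper subdomains of $\C$, all containing the points $\alpha$ and $a$. Let $P\colon\Omega_1\to\Omega_0$ be holomorphic, and suppose that $P\colon\Omega_{n+1}\to\Omega_n\setminus\{a\}$ is a covering map for every $n$. If $P(\alpha)=\alpha$ and $P'(\alpha)=e^{2\pi i\theta}$ with $\theta$ irrational, then $\bigcap_n\Omega_n$ contains a compact connected set that contains $\alpha$ and $a$.
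\end{thm}

\subsection*{Coordinates}
Call a simply connected domain $D$ \emph{admissible} if $\Omega_{n+1}\subset D\subset\Omega_n$ for some $n$. The preimage $D'$ of $D$ in $\Omega_{n+1}$ is then a subdomain of $D$, and $P\colon D'\to D\setminus\{a\}$ is a universal covering. Put $y=y(D)=\Gr_D(a,\alpha)/2\pi$. Composing $z\mapsto e^{2\pi iz}$ with a Riemann map, we obtain a $1$-periodic covering
\[ \psi\colon\HH\to D\setminus\{\alpha\}\quad\text{with}\quad \Gr_D(\psi(z),\alpha)=2\pi\im z\quad\text{and}\quad\psi(iy)=a. \]
The branch of $P^{-1}$ that fixes $\alpha$ is univalent on the topological disc $\{\alpha\}\cup\psi(\{\im z>y\})$. It lifts under $\psi$ to a map $G\colon\{\im z>y\}\to\HH$ with $G(z)-z\to-\theta$ as $\im z\to\infty$. We shall also use the standard formula
\begin{equation}\label{eqn:density}
\frac{\rho_{D\setminus\{a\}}}{\rho_D}=\frac{\sinh\Gr_D(\cdot,a)}{\Gr_D(\cdot,a)} .
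\end{equation}

\begin{lem}[Admissible domains]\label{lem:admissible}
The map $G$ is a near-rotation of size $y(D)$. Moreover, let $(y_k)$ be a sequence that decreases strictly to zero, with $y_k<y(\Omega_0)$. Then there is a decreasing sequence of admissible domains $D_k$ with $y(D_k)=y_k$, and $\bigcap_k D_k=\bigcap_n\Omega_n$.
\end{lem}

\begin{proof}
Write $x=\psi(z)$ and $x'=\psi(G(z))$, so that $P(x')=x$. Define
\[ 2\pi V_1=\Gr_D(x,\alpha)-\Gr_{D'}(x',\alpha),\qquad 2\pi V_2=\Gr_D(x',\alpha)-\Gr_{D'}(x',\alpha). \]
Then $\im G(z)-\im z=V_2-V_1$. Both functions are non-negative, by the Schwarz lemma for $P$ and for the inclusion $D'\to D$. As functions of $x$, both extend harmonically to $\alpha$. Since $|P'(\alpha)|=1$, \eqref{eqn:density} shows that their common value there is
\[ \frac1{2\pi}\log\frac{\rho_{D'}(\alpha)}{\rho_D(\alpha)}=\frac1{2\pi}\log\frac{\sinh 2\pi y}{2\pi y}\leq 2y^2 . \]
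This proves the first claim.

The same formula shows that $y(\Omega_n)\to0$. Indeed, otherwise the conformal radius of $\Omega_n$ at $\alpha$ would tend to zero, while the hyperbolic distance from $\alpha$ to $a$ stayed bounded. Koebe's theorem would then give $a=\alpha$, although $P$ omits $a$.

It remains to show that, if $\Omega_{n+1}\subset D\subset\Omega_n$ and $y(\Omega_{n+1})<y\leq y(D)$, then some admissible domain between $\Omega_{n+1}$ and $D$ realises the value $y$. Exhaust $\Omega_{n+1}$ by relatively compact Jordan domains $U_i$ containing $\alpha$ and $a$. Uniformising the annulus $D\setminus\overline{U_i}$ gives a continuous increasing family of simply connected domains from $U_i$ to $D$. For one of them, the Green's function at $(a,\alpha)$ equals $2\pi y$. A Carath\'eodory limit of these domains as $i\to\infty$ is as required.
\end{proof}

Let $M\geq10M_0$ be a constant, to be fixed in the next lemma. We apply Lemma~\ref{lem:admissible} with
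\[ y_k=\frac1{Mq_k}, \]
for all sufficiently large $k$. Let $\psi_k$ and $G_k$ be the maps associated with $D_k$, and set
\[ \E_k(z)=G_k^{q_k}(z)+p_k-z . \]
By Lemma~\ref{lem:rotation}(c), $|\E_k|\leq2/q_k$ on $\{\im z\geq M_0y_k\}$.

\subsection*{The return map stays away from the identity}
Let $S_k$ be the closed disc of radius $y_k$ around $2iM_0y_k$.

\begin{lem}[Lower bound near the singular value]\label{lem:nontrivial}
If $M$ is large enough, then there is $c>0$ such that $\max_{S_k}|\E_k|\geq cy_k$ for all large $k$.
\end{lem}

\begin{proof}
We omit the index $k$ where possible. Let $z_j=G^j(2iM_0y)$ and $x_j=\psi(z_j)$. Identify both $(D,x_0)$ and $(D',x_1)$ with $(\D,0)$, in such a way that $a$ is positive and $P$ becomes a covering $h_k\colon\D\to\D\setminus\{a\}$ with $h_k'(0)>0$. The hyperbolic distance from $x_0$ to $a$ tends to $\log(2M_0)$ as $k\to\infty$. So $h_k$ converges to a universal covering $h$ of a punctured disc, which depends only on $M_0$. Fix $R$ such that $h$ is not injective on the hyperbolic ball $\B$ of radius $R$ around $0$. Regarded as a subset of $D'$, this ball lies in the ball of radius $R$ around $x_1$ in $D$.

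We claim that the branch of $P^{-(q-1)}$ that takes $x_1$ to $x_q$ extends to $\B$. For $\im z\leq1$,
\[ \Gr_D(\psi(z),a)=\log\left|\frac{\sin\pi(z+iy)}{\sin\pi(z-iy)}\right|\leq\frac{Cy\im z}{\dist(\re z,\Z)^2}. \]
So parts (a) and (b) of Lemma~\ref{lem:rotation} give
\[ \sum_{j=1}^{q-1}\Gr_D(x_j,a)\leq CM_0y^2q^2=CM_0/M^2 . \]
Let $M$ be large in terms of $R$ and $M_0$. Then, for $1\leq j<q$, the ball of radius $R+2$ around $x_j$ in $D$ omits $a$. Hence it carries a branch of $P^{-1}$ that takes $x_j$ to $x_{j+1}$. By \eqref{eqn:density} and Harnack's inequality, on the ball of radius $R+1$ this branch expands the metric of $D$ by a factor of at most $1+C(R)\Gr_D(x_j,a)$. For large $M$ the product of these factors is at most $(R+1)/R$. So the branches can be applied to $\B$ one after another. This proves the claim, and yields a univalent map $J_k\colon\B\to D\cong\D$.

Near $x_1$ we have $J_k=P^{-q}\circ P$, where $P^{-q}$ is the branch represented by $G^q$ on $S_k$. The set $\psi(S_k)$ contains a fixed neighbourhood of $0\in\D$. If $\max_{S_k}|\E_k|/y_k\to0$ along a subsequence, then $J_k\to h$ near $0$, and hence on $\B$ by Vitali's theorem. By Hurwitz's theorem $h$ is then injective on $\B$, which is a contradiction.
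\end{proof}

We now fix $M$. For the rest of this section, constants may depend on $M$ but not on $k$.

\begin{lem}[Small displacement forces large height]\label{lem:barrier}
Let $t\geq1/q_k$ and $\lambda>0$. Suppose that $|\E_k|\leq\lambda t$ on a path in $\{t\leq\im z\leq2t\}$ that joins the two boundary lines of this strip. Then $\log(1/\lambda)\leq Cq_kt$.
\end{lem}

\begin{proof}
We omit the index $k$, and may assume that $\lambda qt\leq1$. By Lemma~\ref{lem:rotation}, some $G^j$ with $j<q$, followed by an integer translation, takes the initial point of the path to within $4t$ of the imaginary axis. The image path has heights between $t-y$ and $2t+y$, and diameter at least $t/2$. By \eqref{eqn:commute}, $|\E|\leq2\lambda t$ on it.

Consider the harmonic measure of the image path in $\{\im z>M_0y\}$. By Beurling's estimate and Harnack's inequality, it is at least $c$ on the segment $[-t,t]+it/2$. By the maximum principle in the strip $\{M_0y<\im z<t/2\}$, it is therefore at least $cy/t$ on $S_k$. The two-constants theorem, applied to $q\E/2$, and Lemma~\ref{lem:nontrivial} now give
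\[ c\,qy\leq(\lambda qt)^{cy/t}. \]
Since $qy=1/M$, it follows that $\log(1/\lambda)\leq Cqt+\log(qt)\leq Cqt$.
\end{proof}

\subsection*{Passing from one domain to the previous one}
The inclusion $D_{k+1}\to D_k$ lifts to a univalent map $\omega_k\colon\HH\to\HH$ with $\omega_k(iy_{k+1})=iy_k$. The function $\omega_k(w)-w$ is $1$-periodic, has a finite limit at $i\infty$, and has non-negative imaginary part. Near $i\infty$ we have
\begin{equation}\label{eqn:conjugacy}
\omega_k\circ G_{k+1}^j=G_k^j\circ\omega_k .
\end{equation}
The next estimate says that $\omega_k$ can move a point far to the side only by raising it a comparable amount.

\begin{prop}[Horizontal and vertical displacement]\label{prop:step}
There are constants $L$ and $C$ such that the following holds for all large $k$. If $w=\xi+i\eta$ with $\eta\geq L/q_{k+1}$, and $\omega_k(w)=\xi'+i\eta'$, then $\eta'\geq1/q_k$ and
\[ |\xi'|\leq|\xi|+C(\eta'-\eta)+\frac C{q_k}\Bigl(1+\log^+(q_k\eta)+\frac{|\xi|}\eta\Bigr). \]
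\end{prop}

\begin{proof}
Write $q=q_k$, $\delta=1/q_{k+1}$, $\omega=\omega_k$ and $v(w)=\omega(w)-w$.

\smallskip\noindent
\emph{Step 1. The height.} Let $\eta\geq10\delta$, and consider the vertical half-line above $w$. By Lemma~\ref{lem:rotation}(c), the map $G_{k+1}^q+p_k$ moves its points by at most $2\delta$, and hence by a hyperbolic distance of at most $C\delta/\eta$. Let $t=\max(\eta',1/q)$. The image of the half-line under $\omega$ has a last point at height $t$. From there on, \eqref{eqn:conjugacy} holds for $j=q$ by analytic continuation. So the Schwarz lemma gives $|\E_k(z)|\leq C(\delta/\eta)\im z$ on this part of the image. By Lemma~\ref{lem:barrier},
\[ \log(\eta/\delta)\leq Cq\max(\eta',1/q). \]
Hence we can choose $L\geq10$ such that $\eta\geq L\delta$ implies $\eta'\geq1/q$ and $\log(\eta/\delta)\leq Cq\eta'$.

If $L\delta\leq\eta\leq1/q$, it follows that $\log(\eta/\delta)\leq Cq(\eta'-\eta)+C$. If $\eta\geq1/q$, then the minimum principle for $\im v$ on $\{\im w\geq1/q\}$ gives $\log(1/(q\delta))\leq Cq(\eta'-\eta)+C$. (This is trivial when $1/q<L\delta$.) So, for all $\eta\geq L\delta$,
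\begin{equation}\label{eqn:height}
\log(\eta/\delta)\leq Cq(\eta'-\eta)+C+\log^+(q\eta).
\end{equation}

\smallskip\noindent
\emph{Step 2. The derivative.} Let $t_*=\min(L\delta,1/q)$. On $\{\im w\geq t_*\}$ we have $\im\omega\geq1/q$, so \eqref{eqn:conjugacy} holds there for all $j\leq q$. We claim that
\begin{equation}\label{eqn:derivative}
|v'(w)|\leq\frac C{q\im w}\qquad(\im w\geq t_*).
\end{equation}
First let $t_*\leq\im w\leq4/q$. By Lemma~\ref{lem:rotation}(c), the maps $T=G_{k+1}^{q_{k-1}}+p_{k-1}$ and $\tilde T=G_k^{q_{k-1}}+p_{k-1}$ both move points by an amount between $1/(4q)$ and $2/q$. The disc $B(w,\im w/20)$ omits $T(w)$, so its image under $\omega$ omits $\tilde T(\omega(w))$. Koebe's one-quarter theorem now gives \eqref{eqn:derivative}.

Next consider a point at height $2/q$. By \eqref{eqn:conjugacy} and Lemma~\ref{lem:rotation}(a), $\im v$ changes by at most $C/q$ along the first $q$ points of its orbit under $G_{k+1}$. Modulo one, these points are $C/q$-dense along the line at height $2/q$, and $|v'|\leq C$ between heights $1/q$ and $4/q$. So the oscillation of $\im v$ is at most $C/q$ on this line, and hence on the half-plane above it. The gradient estimate for harmonic functions gives \eqref{eqn:derivative} for $\im w\geq4/q$.

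\smallskip\noindent
\emph{Step 3. Integration.} The point $it_*$ is within hyperbolic distance $\log(LM)$ of $iy_{k+1}$. Hence $\omega(it_*)$ is within the same distance of $iy_k$, and $|\re v(it_*)|\leq C/q$. Integrate \eqref{eqn:derivative} vertically from $it_*$ to $i\eta$, and then horizontally to $w$. Since $t_*\geq\delta$, we get
\[ |\xi'-\xi|\leq\frac Cq\Bigl(1+\log\frac\eta\delta+\frac{|\xi|}\eta\Bigr). \]
Together with \eqref{eqn:height}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nest}]
Let $\gamma_N=\psi_N(i[y_N,\infty))\cup\{\alpha\}$ be the geodesic from $a$ to $\alpha$ in $D_N$. It is enough to show that, for each large $m$, all $\gamma_N$ with $N\geq m$ lie in one compact subset of $D_m$. Any Hausdorff limit of the $\gamma_N$ is then a continuum as required.

Let $z_N=i\eta_N$ with $\eta_N\geq y_N$, and define $z_k=\xi_k+i\eta_k=\omega_k(z_{k+1})$ for $m\leq k<N$. All these points represent the same point $x\in\gamma_N$, and $\eta_k\geq\eta_{k+1}$. Let $\Lambda\geq L$ be a constant to be chosen below. If $\eta_m\geq\Lambda/q_m$, then $x$ lies in the compact set $\{\alpha\}\cup\psi_m(\{\im z\geq y_m\})$.

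Otherwise, let $l\in[m,N]$ be maximal with $\eta_l<\Lambda/q_l$. We shall show that the hyperbolic distance from $z_l$ to $iy_l$ is bounded by a constant. By the Schwarz lemma, this constant then bounds the distance from $x$ to $a$ in $D_m$, which completes the proof.

The claim is clear if $l=N$, so let $l<N$. Then Proposition~\ref{prop:step} applies to $z_{j+1}$ for $l\leq j<N$. Suppose that $l\leq k<N$, and that $|\xi_j|\leq A\eta_j$ for all $j>k$ and some $A>0$. Summing the inequalities of the proposition over $j\geq k$, we obtain
\begin{equation}\label{eqn:sum}
|\xi_k|\leq C\eta_k+C\sum_{j\geq k}\frac{1+A+\log^+(q_j\eta_k)}{q_j}\leq C_2\eta_k+\frac{C_2(1+A)}{q_k}.
\end{equation}
Here we used $\log^+(q_j\eta_k)\leq q_k\eta_k+\log(q_j/q_k)$ and $q_{j+2}\geq2q_j$. The constant $C_2$ does not depend on $A$ or $\Lambda$.

Choose $A=2C_2$ and $\Lambda=\max(L,1+A)$. If $k>l$, then $1/q_k\leq\eta_k/\Lambda$, and \eqref{eqn:sum} gives $|\xi_k|\leq A\eta_k$. Since $\xi_N=0$, this inequality holds for all $k>l$ by downward induction. Finally, \eqref{eqn:sum} for $k=l$ gives $|\xi_l|\leq C/q_l$, while $1/q_l\leq\eta_l<\Lambda/q_l$. As $y_l=1/(Mq_l)$, the claim follows.
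\end{proof}

\section{Maps with an irrationally indifferent cycle}\label{sec:neutral}

Throughout this section, $f$ has an irrationally indifferent cycle $\alpha_0,\dots,\alpha_{\nu-1}$, indexed modulo $\nu$. It is classical that the orbit of $a$ is then infinite and does not escape, since it accumulates on the cycle or on the boundaries of its Siegel discs. (The proof of \cite[Theorem~11.17]{Mi} applies to $f$.)

\begin{proof}[Proof of Theorem~\ref{thm:continuum}]
Let $\Gamma$ be the set from Theorem~\ref{thm:periodic}. It is closed and forward-invariant, and the points $\alpha_j$ lie in different components of $\C\setminus\Gamma$. Each of these components meets $J(f)$, because other rays tend to infinity between any two rays of $\Gamma$. Join each $\alpha_j$ to a point of $J(f)$ by an arc in $\C\setminus\Gamma$. Choose $R$ such that the half-plane $\{\re z<R\}$ contains these arcs, and is visited infinitely often by the orbit of $a$. Let $K$ be the corresponding set from Proposition~\ref{prop:rays}(b).

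The open sets $W_n=\C\setminus f^{-n}(K\cup\Gamma)$ are decreasing, and their intersection contains no escaping point. Each of them contains $a$ and the cycle. Their components are simply connected by Theorem~\ref{thm:AR}(e). Let $W_n^j$ be the component that contains $\alpha_j$. The map $f\colon W_{n+1}^j\to W_n^{j+1}$ is a conformal isomorphism if $a\notin W_n^{j+1}$. Otherwise it is a universal covering of $W_n^{j+1}\setminus\{a\}$.

The domains $W_0^j$ are pairwise disjoint, so we may label the cycle such that $a\notin W_0^j$ for $j\neq0$. Set
\[ \Omega_n=W^0_{n\nu},\qquad P=f^\nu,\qquad\alpha=\alpha_0 . \]
Suppose that $a\notin\Omega_n$ for some $n$. Then $P\colon\Omega_{n+1}\to\Omega_n$ is a conformal isomorphism with $|P'(\alpha)|=1$, and so $\Omega_{n+1}=\Omega_n$ by the Schwarz lemma. By Montel's theorem, $\Omega_n$ lies in the Fatou set. This is impossible, since $P^n(\Omega_n)$ omits only finitely many points of $\Omega_0$, which meets the perfect set $J(f)$.

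Thus $a\in\Omega_n$ for all $n$, and Theorem~\ref{thm:nest} provides the desired continuum $X\subset\bigcap_n\Omega_n$.
\end{proof}

We now use $X$ in place of a curve from $a$ to infinity. The last part of the argument is a special case of the itinerary argument of \cite[\S6]{AR}.

\begin{prop}[Separation for Siegel and Cremer maps]\label{prop:separation}
Any two distinct escaping endpoints of $f$ are separated in $I(f)$.
\end{prop}

\begin{proof}
We keep the notation of the preceding proof. The set $Y=X\cup f^{-\nu}(X)$ is closed and contains no escaping point. Suppose that $z\neq w$ are escaping endpoints that are not separated in $I(f)$. Then the same is true of $z_n=f^n(z)$ and $w_n=f^n(w)$, unless they coincide. In either case they lie in one component of $\C\setminus f^{-1}(Y)$. Let $Z_n$ be a path that joins them in this component. If both points belong to $K$, as they do for large $n$, we add to $Z_n$ the two arcs of $K$ that join them to infinity.

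The set $f(Z_n)\cup f^{\nu+1}(Z_n)$ is closed and disjoint from $X$. So it is avoided by some arc $\beta\subset\Omega_0$ from $\alpha$ to $a$, which we take to end with a horizontal segment. Let $\beta'\subset\Omega_1$ be the lift of $\beta\setminus\{a\}$ under $P$ that starts at $\alpha$. It tends to infinity and avoids $f(Z_n)$. Hence $\beta\cup\beta'$ contains a simple curve $\gamma$ from $a$ to infinity that avoids $f(Z_n)$ and eventually agrees with $\beta'$. The preimages of $\gamma$ cut the plane into strips on which $f$ is injective, and $Z_n$ lies in one of them.

By induction, $z_n\neq w_n$ for all $n$. Replacing $z$ and $w$ by iterates, we may assume that both lie in $K$. They then have unbounded addresses $\rr\neq\rr'$.

The curve $f^{\nu-1}(\beta')$ ends with a horizontal half-line that tends to the left. If $\nu=1$, then the preimages of $\gamma$ tend to the right with heights converging to the odd multiples of $\pi$. So $r_n=r_n'$ for all $n$, which is a contradiction.

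Now let $\nu\geq2$. For $0\leq j\leq\nu-2$, the curve $f^j(\beta')$ tends to the right with height converging to some $2\pi s_j$. Here $s_{\nu-2}\in\Z+\frac12$, and the other $s_j$ are integers. These numbers do not depend on $n$ or $\beta$, because the far end of $f^{\nu-1}(\beta')$ lies in a left half-plane on which the branch of $f^{-(\nu-1)}$ into $\Omega_1$ is single-valued. Let $\s=s_0\dots s_{\nu-2}\infty$ be this \emph{intermediate address} of $\gamma$. In the vertical order, the preimages of $\gamma$ occupy the positions $m\s$, $m\in\Z$. Hence, for every $n$, the addresses $\sigma^n(\rr)$ and $\sigma^n(\rr')$ belong to a common lexicographic interval $(m\s,(m+1)\s)$.

Suppose that $r_n\neq r'_n$. Then $|r_n-r_n'|=1$, and $\s$ lies between $\sigma^{n+1}(\rr)$ and $\sigma^{n+1}(\rr')$. So these two addresses agree with $\s$ until they first differ from each other, which happens at some position $j\leq\nu-2$. Their entries at that position again differ by $1$, and $s_j$ lies weakly between them. Repeating the argument, we see that all entries of $\rr$ after position $n$ have modulus at most $\max_j|s_j|+1$. This is impossible, since $\rr$ is unbounded.
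\end{proof}

\section{Rays landing at repelling periodic points}\label{sec:landing}

We now prove Theorem~\ref{thm:landing}. Suppose that $a\notin I(f)$, and let $\alpha$ be a repelling periodic point of period $\nu$ and multiplier $\mu$. In this section, constants are independent of the large number $R$ that we choose next.

\subsection*{Stopping the singular orbit}
There are arbitrarily large $R$ for which we can find $j_0\leq\infty$ such that
\begin{equation}\label{eqn:record}
\re f^j(a)\leq R\ \text{ for all $j\leq j_0$},\qquad\text{and}\qquad |f^{j_0}(a)-a|=e^R\ \text{ if $j_0<\infty$}.
\end{equation}
Indeed, if the real parts of the orbit are bounded from above, we take $j_0=\infty$. Otherwise, since they do not tend to infinity, there are infinitely many $j$ such that $\re f^j(a)$ exceeds all earlier values and is at least as large as the next one. We then take $R=\re f^j(a)$ and $j_0=j+1$.

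Fix such an $R$, and set $H=\{\re z>R\}$ and $N=\lfloor e^{R/4}\rfloor$. Call an integer $m$ \emph{small} if $2\pi|m|\leq e^{R/2}$, and call a finite word or an address small if all its entries are. For $n\geq-1$ let $t_n=F^{-n}(3R)$. For $n\geq0$, the \emph{segment of level $n$} of a ray is
\[ \beta_n(\s)=g_{\s}([t_n,t_{n-1}]). \]
Let $\B^*$ be the hyperbolic ball of radius $5R$ around the point $2R$ in $H$. If $\s$ is small, then \eqref{eqn:tail} shows that $\beta_0(\s)\subset\B^*$, and that $\beta_0(\s)$ is covered by at most $CR$ discs $B(\zeta,\re\zeta/20)$ with $\zeta\in\beta_0(\s)$.

As in Przytycki's method of shrinking neighbourhoods \cite{P}, we shall give up a little of the domain at each pullback. Identify $(H,2R)$ with $(\D,0)$, and let $\B_n\subset H$ correspond to $B(0,1-ne^{-20R})$. The hyperbolic diameter of $\B_{n+1}$ in $\B_n$ is at most $CR$. The domain $\B=\B_{N+1}$ contains the ball of radius $6R$ around $2R$, and its hyperbolic density at $\zeta\in\B^*$ is comparable to $1/\re\zeta$.

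\begin{lem}[Inverse branches]\label{lem:branches}
For each small word $u=u_0\dots u_{n-1}$ with $1\leq n\leq N$, there is a branch $\phi_u\colon\B\to\C$ of $f^{-n}$ such that
\[ \phi_u(g_{\s}(t))=g_{u\s}(F^{-n}(t))\qquad\text{for all small $\s$ and $t\in[t_0,t_{-1}]$}. \]
Moreover $f\circ\phi_{mu}=\phi_u$, $\phi_u(\B)\subset B(2\pi iu_0,CRn)$, and $|\phi_u'(\zeta)|\re\zeta\leq C$ for $\zeta\in\B^*$.
\end{lem}

\begin{proof}
Let $L_m(z)=\operatorname{Log}(z-a)+2\pi im$ on $H$, and let
\[ Q=\{z\colon|\re z-t_{-1}|\leq1,\ |\im z|\leq e^{R/2}+1\}. \]
This rectangle contains $g_{\s}(t_{-1})$ for all small $\s$. Both $Q$ and $L_m(Q)$, for small $m$, lie in $\B^*$. Also $L_m(Q)\subset B(2\pi im,4R)$ and $L_m(g_{\s}(t_{-1}))=g_{m\s}(t_0)$.

We construct $\phi_u$ on $\B_n$ by induction on $n$, in such a way that $f\circ\phi_{mu}=\phi_u$ and
\begin{equation}\label{eqn:Q}
\phi_{ul}=\phi_u\circ L_l\quad\text{on }Q .
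\end{equation}
For the empty word we take the identity, and for words of length one we take $\phi_m=L_m$.

Suppose that the branches are defined for words of length at most $n$, and let $u=u'l$ have length $n$. The map $\phi_u$ is univalent, and $f$ is injective on its image. So this image contains no disc of radius greater than $\pi$, and Koebe's theorem gives $|\phi_u'|\leq C\rho_{\B_n}$. This implies the derivative bound, and shows that $\phi_u(\B_{n+1})$ has diameter at most $CR$. By \eqref{eqn:Q}, this set meets $\phi_{u'}(\B_n)$. Inductively, $\phi_u(\B_{n+1})\subset B(2\pi iu_0,CRn)$. As $n\leq N$, it follows that
\begin{equation}\label{eqn:bounded}
|\phi_u-a|<e^R\quad\text{on }\B_{n+1}.
\end{equation}

We claim that $a\notin\phi_u(\B_{n+1})$. Indeed, if $a=\phi_u(\zeta)$, then $f^n(a)=\zeta\in H$, so $n>j_0$ by \eqref{eqn:record}. But then $f^{j_0}(a)=\phi_{u''}(\zeta)$ for a non-empty final part $u''$ of $u$, and \eqref{eqn:bounded} for $u''$ contradicts \eqref{eqn:record}.

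Hence every branch of $\log(\phi_u-a)$ is defined on $\B_{n+1}$. On $Q$, the map $\phi_{mu'}\circ L_l$ is such a branch, and we let $\phi_{mu}$ be its extension. This completes the construction. The formula for $\phi_u(g_{\s}(t))$ holds at $t=t_{-1}$ by \eqref{eqn:Q} and induction, and hence on the whole segment by uniqueness of path lifting.
\end{proof}

\subsection*{Rays near the periodic point}
Let $\chi$ be univalent on $B(0,2)$, with $\chi(0)=\alpha$ and $f^\nu(\chi(\zeta/\mu))=\chi(\zeta)$. Write $U_r=\chi(B(0,r))$, and let $\Theta\colon U_2\to U_2$ be the branch of $f^{-\nu}$ that fixes $\alpha$. Iterated preimages of a fixed ray are dense in $J(f)$. So we can choose, independently of $R$, a point $x\in U_1$ on a ray with bounded address $\s^0$. For large $R$, this address is small, and $x\in\beta_{n_0}(\s^0)$ with $1\leq n_0\leq R$. Then
\[ \Theta^k(x)\in\beta_{n_0+k\nu}(\s^k)\quad\text{for addresses $\s^k$ with}\quad\sigma^\nu(\s^k)=\s^{k-1}. \]

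The address $\s^k$ is small as long as $n_0+k\nu\leq N$. To see this, add the entries one at a time. Suppose that $\s$ is small, that $n\leq N$, and that $\beta_n(m\s)$ contains one of the points $f^i(\Theta^k(x))$, $0\leq i<\nu$. These points lie in a fixed bounded set. Since $\beta_n(m\s)=\beta_n(0\s)+2\pi im$, Lemma~\ref{lem:branches} gives $2\pi|m|\leq CRN\leq e^{R/2}$.

\begin{lem}[Two rays share a branch]\label{lem:share}
If $R$ is large enough, then there are integers $1\leq l<l'\leq\lceil R^3\rceil$, a small word $u$ of length $n\leq n_0+l\nu$, and points $z\in\beta_n(\s^l)$ and $z'\in\beta_n(\s^{l'})$, with the following properties.
\begin{enumerate}[(a)]
\item The word $u$ is non-empty, and both $\s^l$ and $\s^{l'}$ begin with it.
\item The arc of $g_{\s^l}$ from $\Theta^l(x)$ to $z$, and the arc of $g_{\s^{l'}}$ from $\Theta^{l'}(x)$ to $z'$, lie in $\overline{U_1}$.
\item Some disc in $\phi_u(\B)\cap U_2$ contains both $z$ and $z'$.
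\end{enumerate}
\end{lem}

\begin{proof}
Let $k=\lceil R^3\rceil$. Follow $g_{\s^k}$ from $\Theta^k(x)$ towards infinity until it first meets $\partial U_1$. This arc does not reach the segment of level zero, which lies in $H$. So it meets at most $2k\nu$ segments. For $0\leq i<k$, let $\ell_i$ be the subarc that ends at the first point on $\partial U_{|\mu|^{-i}}$ and begins at the last earlier point on $\partial U_{|\mu|^{-i-1}}$. These subarcs have disjoint interiors. Hence, for at least $k/2$ values of $i$, the arc $\ell_i$ meets at most $8\nu$ segments.

For such $i$, the arc $f^{i\nu}(\ell_i)$ has diameter at least $c$. It lies on the ray $g_{\s^{k-i}}$, and is joined to $\Theta^{k-i}(x)$ along this ray within $\overline{U_1}$. It is covered by at most $8\nu$ segments, with levels between $1$ and $n_0+(k-i)\nu$. Each of these is covered by the images of $CR$ discs $B(\zeta,\re\zeta/20)$ under one of our branches. By Koebe's distortion theorem, the arc therefore contains a point $z_i=\phi_{u^i}(\zeta_i)$ such that
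\[ \varrho_i:=|\phi_{u^i}'(\zeta_i)|\re\zeta_i\in[c/R,C]. \]
Here $u^i$ is an initial word of $\s^{k-i}$, and $\zeta_i$ lies on the corresponding segment of level zero. By the one-quarter theorem, there is $c'>0$ such that
\[ B(z_i,c'/R)\subset\phi_{u^i}\bigl(B(\zeta_i,\re\zeta_i/20)\bigr)\cap U_2 . \]

We have at least $R^3/2$ indices, which is much more than $R^2\log R$. So there are $i>i'$ with $|z_i-z_{i'}|<c'/R$ and $1/2\leq\varrho_i/\varrho_{i'}\leq2$. Let $n$ and $n'$ be the lengths of $u^i$ and $u^{i'}$. If $n<n'$, then $f^n\circ\phi_{u^{i'}}=\phi_v$ for a non-empty word $v$. The distortion theorem for $\phi_{u^i}$ gives
\[ |\phi_v'(\zeta_{i'})|\re\zeta_{i'}=|(f^n)'(z_{i'})|\,\varrho_{i'}\geq c\,\frac{\varrho_{i'}}{\varrho_i}\re\zeta_i\geq cR, \]
which contradicts Lemma~\ref{lem:branches} for large $R$. The case $n>n'$ is symmetric, so $n=n'$.

Two branches of $f^{-n}$ on $\B$ whose images intersect are equal. As different rays are disjoint, it follows that $u^i=u^{i'}$. The lemma holds with $l=k-i$, $l'=k-i'$, $z=z_i$ and $z'=z_{i'}$.
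\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:landing}]
Use the notation of Lemma~\ref{lem:share}, and set
\[ q=(l'-l)\nu,\qquad j=\lceil R^4\rceil,\qquad m=n+j\nu . \]
For large $R$, all levels that occur below are less than $N$.

By (b), $\Theta^j$ maps the arc from $\Theta^l(x)$ to $z$ onto an arc of $g_{\s^{l+j}}$. So the branch given by the first $m$ entries of $\s^{l+j}$ agrees with $\Theta^j\circ\phi_u$ near $\phi_u^{-1}(z)$. Likewise, the branch given by the first $m$ entries of $\s^{l'+j}$ agrees with $\Theta^j\circ\phi_u$ near $\phi_u^{-1}(z')$. By (c) and analytic continuation, the two branches are equal, and hence so are the two words.

Write $\s=\s^{l'+j}$, so that $\sigma^q(\s)=\s^{l+j}$. We have shown that $\s$ and $\sigma^q(\s)$ share their first $m$ entries. So $\s$ shares its first $m+q$ entries with a small address $\rr$ that satisfies $\sigma^q(\rr)=\rr$. We claim that $g_{\rr}$ lands at $\alpha$.

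Let $m<n'\leq m+q$, and let $v$ be the common initial word of $\s$ and $\rr$ of length $n'$. We have $n<n'-j\nu\leq n_0+l'\nu$. So the segment $\beta_{n'-j\nu}(\s^{l'})$ meets the arc from $\Theta^{l'}(x)$ to $z'$, say in $\phi_{v'}(\zeta)\in\overline{U_1}$. Here $v'$ is an initial word of $\s^{l'}$, and $\zeta\in\B^*$. As before, $\phi_v=\Theta^j\circ\phi_{v'}$ near $\zeta$. Thus
\[ |\phi_v(\zeta)-\alpha|\leq C|\mu|^{-j}\qquad\text{and}\qquad|\phi_v'(\zeta)|\re\zeta\leq C|\mu|^{-j}. \]
The hyperbolic diameter of $\B^*$ in $\B$ is at most $CR$. By Koebe's theorem, the set $\phi_v(\B^*)$, which contains $\beta_{n'}(\rr)$, lies within distance $e^{CR}|\mu|^{-j}$ of $\alpha$. Since $j\geq R^4$ and $q/\nu\leq\lceil R^3\rceil$, we conclude for large $R$ that
\[ g_{\rr}([t_{m+q},t_m])\subset\Theta^{q/\nu}(U_1). \]

On the set $\Theta^{q/\nu}(U_1)$, the map $f^q$ is injective with inverse $\Theta^{q/\nu}$. It takes $g_{\rr}(t_{m+q})$ to $g_{\rr}(t_m)$. Hence $\Theta^{q/\nu}$ maps the above arc onto its continuation $g_{\rr}([t_{m+2q},t_{m+q}])$, and so on inductively. Therefore $g_{\rr}(t)\to\alpha$ as $t\to0$.
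\end{proof}

\section{Proof of the main results, and further questions}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:AR}(a), only total separation needs to be shown. If $a\in I(f)$, it holds by Theorem~\ref{thm:AR}(b). If $f$ has an irrationally indifferent cycle, it holds by Proposition~\ref{prop:separation}. In all other cases, Theorem~\ref{thm:landing} shows that the hypotheses of Theorem~\ref{thm:AR}(c) are satisfied.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
By Theorems~\ref{thm:main} and~\ref{thm:AR}(d), the closure of a path-connected component of $I(f)$ contains at most one escaping endpoint. The set $\Et(f)$ is infinite and completely invariant, and hence dense in $J(f)$. Since $J(f)$ is perfect, each of its non-empty relatively open subsets contains infinitely many escaping endpoints. So no such subset lies in the closure of the component.
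\end{proof}

We close with two questions that our arguments leave open. The first is whether the continuum in Theorem~\ref{thm:continuum} can always be taken to be an arc, as predicted in \cite[\S8]{AR}. For invariant Siegel discs of bounded type, this follows from \cite{FYZ}. The second concerns other functions of finite order with bounded singular set, for which the escaping endpoints together with $\infty$ form a connected set \cite[Theorem~1.9]{AR}. For which of these functions is $\infty$ an explosion point? Both Section~\ref{sec:continuum} and Section~\ref{sec:landing} use in an essential way that there is only one singular value.

\end{document}
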